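\documentclass[12pt, a4paper]{amsart}

\usepackage{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\DeclareMathOperator{\tr}{tr}
\newcommand{\Rm}{\mathrm{Rm}}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\Sc}{\mathrm{Sc}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\mc}{\mathcal}
\newcommand{\e}{\varepsilon}
\newcommand{\p}{\partial}

\begin{document}

\title[Surgery under Quadratic Pinching]{Ricci Flow with Surgery for Quadratically Pinched Manifolds and Submanifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the condition $|\Rm|^2<c|\Ric|^2$, an intrinsic form of the quadratic pinching used in high codimension mean curvature flow. We show that for $k\leq\e n$, where $\e$ is a universal constant, a closed $n$-manifold carries a metric of positive scalar curvature with $|\Rm|^2<\frac{2}{n-k-1}|\Ric|^2$ if and only if it bounds an orbifold built from handles of index less than $k$. The pinching constant is sharp for every such $k$. The proof constructs a Ricci flow with surgery along all of the cylinders $\Sp^{n-j}\times\R^j$ with $j<k$. The result applies in particular to submanifolds of any codimension satisfying $|h|^2<\frac{1}{n-k}|H|^2$.
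\end{abstract}

\maketitle

\section{Introduction}

This paper concerns closed manifolds with quadratically pinched curvature and their evolution by the Ricci flow $\p_tg=-2\Ric$. For an integer $k\geq1$, we call a metric on $\mc M^n$ \emph{$k$-pinched} if at every point
\begin{equation}\label{eqn_pinching}
\Sc>0,\qquad |\Rm|^2<\frac{2}{n-k-1}|\Ric|^2 .
\end{equation}
Here $\Sc$ is the scalar curvature, and the norms are the full tensor norms. The ratio $|\Rm|^2/|\Ric|^2$ equals $\frac{2}{n-j-1}$ on the cylinder $\Sp^{n-j}\times\R^j$, which is therefore $k$-pinched exactly when $j<k$.

We are led to this condition by the geometry of submanifolds. Let $h$ and $H$ be the second fundamental form and mean curvature vector of a closed submanifold $\mc M^n$ of Euclidean space. Andrews and Baker \cite{AB10} showed that the inequality
\begin{equation}\label{eqn_extrinsic}
|h|^2<\frac{1}{n-k}|H|^2
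\end{equation}
is preserved by mean curvature flow when $n\geq4k$, and that for $k=1$ the flow then converges to a round point. Lynch and Nguyen \cite{LN21} reproved the convergence theorem by classifying uniformly pinched compact ancient solutions. They observed that for $k=1$ the hypothesis pinches the intrinsic curvature, which allowed them to use a theorem proved by Ricci flow. Later they constructed a mean curvature flow with surgery for $k=2$, and posed the problem of understanding larger $k$ \cite{LN25}.

For the Ricci flow, pinching conditions which force convergence to a space form go back to Hamilton \cite{Ha82} and Huisken \cite{Hu85}; see also \cite{Ma98}, \cite{BW08}. Flows with surgery were introduced by Hamilton \cite{Ha97} and Perelman \cite{Pe03}. They have been developed in dimension four by Chen, Tang and Zhu \cite{CTZ12}, and in higher dimensions by Brendle \cite{Br18}, \cite{Br19} and Brendle and Tsiamis \cite{BT26}. In all of these works the surgeries are performed on necks modelled on $\Sp^{n-1}\times\R$. For mean convex hypersurfaces, Sz\'ekelyhidi \cite{Sz26} has recently constructed a mean curvature flow with surgery which passes through general cylindrical singularities (see also \cite{BSW26}). To our knowledge, no Ricci flow with surgery has been constructed under a curvature condition which allows singularities modelled on $\Sp^{n-j}\times\R^j$ with $j\geq2$.

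Our main result characterises the manifolds which carry a $k$-pinched metric. By a \emph{handle of index $j$} we mean an orbifold $(D^j\times D^{n+1-j})/\Gamma$, where $\Gamma$ is a finite subgroup of $O(j)\times O(n+1-j)$. It is attached along $(\p D^j\times D^{n+1-j})/\Gamma$.

\begin{theorem}\label{thm_main}
There is a universal constant $\e>0$ such that, if $1\leq k\leq\e n$, the following are equivalent for a closed smooth manifold $\mc M^n$.
\begin{enumerate}
\item $\mc M$ carries a $k$-pinched metric.
\item $\mc M$ is diffeomorphic to the boundary of a compact orbifold built from handles of index less than $k$.
\item For every $c>\frac{2}{n-k}$, $\mc M$ carries a metric with $\Sc>0$ and $|\Rm|^2<c|\Ric|^2$.
\end{enumerate}
\end{theorem}

The essential implication is from (1) to (2). It is a consequence of the next theorem.

\begin{theorem}\label{thm_flow}
Let $1\leq k\leq\e n$. Every closed $k$-pinched manifold or orbifold of dimension $n$ is the initial datum of a Ricci flow with surgery, through closed orbifolds, which becomes extinct after finitely many surgeries. Each surgery is performed in a region modelled on $\Sp^{n-j}\times\R^j$ for some $0\leq j<k$. The maximum of $|\Rm|^2/|\Ric|^2$ never increases.
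\end{theorem}

We will see that \eqref{eqn_extrinsic} implies \eqref{eqn_pinching} with the same value of $k$. This gives the following.

\begin{corollary}\label{cor_sub}
Let $1\leq k\leq\e n$. A closed immersed submanifold $\mc M^n$ of Euclidean space, of any codimension, which satisfies \eqref{eqn_extrinsic} bounds a compact orbifold built from handles of index less than $k$.
\end{corollary}

The constant in \eqref{eqn_pinching} is sharp. Indeed, equality holds on the product of $\Sp^{n-k}$ with a flat torus, while (2) implies $H^k(\mc M;\mathbb Q)=0$ by Poincar\'e--Lefschetz duality. Orbifolds cannot be avoided, since every spherical space form is $1$-pinched. For $k\geq3$, every finitely presented group occurs as the fundamental group of a manifold satisfying (2). We have not optimised $\e$, whose size is dictated by the two algebraic lemmas in Section 3, so our results concern high dimensions only. B\"ohm and Wilking have announced that the larger cone $|\Rm|^2\leq\frac{4}{n-2}|\Ric|^2$ is preserved in large even dimensions (see \cite{Wi07}). We do not use this.

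Our surgery procedure differs from the usual one. We do not try to remove the regions of high curvature, and we prove neither a noncollapsing theorem nor a canonical neighbourhood theorem. Instead we cut necks wherever they appear, at every scale, without increasing $|\Rm|^2/|\Ric|^2$. If the curvature became unbounded, we could blow up at points where this ratio is asymptotically largest. The strong maximum principle would force the resulting ancient solution to be a cylinder, and the cylinder would already have been cut.

Section 2 fixes notation. In Section 3 we prove that the pinching is preserved, identify the case of equality, and compare \eqref{eqn_pinching} with \eqref{eqn_extrinsic}. In Section 4 we construct the surgery, allowing necks which are collapsed. Section 5 contains the proofs of the results above.

\section{Preliminaries}

We work in orthonormal frames and sum over repeated indices. The components $R_{ijij}$ (no sum) are the sectional curvatures. For a symmetric two-tensor $b$ and an algebraic curvature tensor $T$, set
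\[
(b\wedge b)_{ijkl}=b_{ik}b_{jl}-b_{il}b_{jk},\qquad T(b)_{ik}=T_{ijkl}b_{jl},
\]
and define $a\wedge b$ by polarisation. The map $b\mapsto T(b)$ is self-adjoint, $|T(b)|\leq|T||b|$, and $\Ric=\Rm(g)$. We also have
\[
\langle T,a\wedge b\rangle=2\langle T(a),b\rangle,\qquad (b\wedge b)(a)=\langle a,b\rangle b-bab,\qquad |b\wedge b|^2\leq2|b|^4 .
\]
We write $\|b\|$ for the operator norm, and throughout the paper
\[
f=\frac{|\Rm|^2}{|\Ric|^2}.
\]
A curvature tensor is \emph{cylindrical of rank $m$} if it is a positive multiple of $P\wedge P$, where $P$ is an orthogonal projection of rank $m$. In that case $f=\frac{2}{m-1}$.

If $W$ is the Weyl tensor and $\Ric_0$ is the traceless Ricci tensor, then
\begin{equation}\label{eqn_decomp}
|\Rm|^2=|W|^2+\frac{4}{n-2}|\Ric_0|^2+\frac{2\,\Sc^2}{n(n-1)},\qquad |\Ric|^2=|\Ric_0|^2+\frac{\Sc^2}{n}.
\end{equation}
In particular, $\{\Sc>0,\ f<c\}$ is an open convex cone for $\frac{2}{n-1}<c<\frac{4}{n-2}$.

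\subsection{Evolution Equations}

Define
\[
q(T)_{ijkl}=\tfrac12T_{ijpr}T_{klpr}+T_{ipkr}T_{jplr}-T_{iplr}T_{jpkr}.
\]
Then $|q(T)|\leq\frac52|T|^2$, and after polarising $q$ the trilinear form $\langle q(T_1,T_2),T_3\rangle$ is fully symmetric \cite{Hu85}, \cite{BW08}. Write $\Box=\p_t-\Delta$. Along the Ricci flow, in an evolving orthonormal frame,
\[
\Box\Rm=2q(\Rm),\qquad\Box\Ric=2\Rm(\Ric),\qquad\Box\Sc=2|\Ric|^2 .
\]
We denote the reaction terms for $|\Rm|^2$ and $|\Ric|^2$ by
\[
R_1=\langle q(\Rm),\Rm\rangle,\qquad R_2=\langle\Rm(\Ric),\Ric\rangle .
\]

The contracted Bianchi identity gives $|\nabla\Ric|^2\geq\frac{3n-2}{2(n-1)(n+2)}|\nabla\Sc|^2$, see \cite{Hu85}. Applying \eqref{eqn_decomp} to $\nabla\Rm$, we obtain
\[
|\nabla\Rm|^2\geq\frac{4}{n-2}|\nabla\Ric|^2-\frac{2|\nabla\Sc|^2}{(n-1)(n-2)}\geq\frac{8}{3n-2}|\nabla\Ric|^2 .
\]
Hence for $0<c\leq\frac{5}{2n}$ the quantity $\mc Q_c=c|\Ric|^2-|\Rm|^2$ satisfies
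\begin{equation}\label{eqn_evolQ}
\Box\mc Q_c\geq\frac18|\nabla\Rm|^2+\frac{4R_2}{|\Ric|^2}\mc Q_c+4|\Rm|^2\left(\frac{R_2}{|\Ric|^2}-\frac{R_1}{|\Rm|^2}\right).
\end{equation}

\subsection{Orbifolds}

Our orbifolds are smooth and effective, except that the base of a bundle is allowed to be ineffective. On a closed orbifold, the Ricci flow exists for a short time and continues while the curvature is bounded. The maximum principle and Shi's local derivative estimates \cite{Sh89} hold as they do on manifolds. We refer to \cite{KL14} for these facts.

A map $\iota$ from a manifold $\mc N$ to a Riemannian orbifold is a \emph{local diffeomorphism} if near each point it lifts to a diffeomorphism onto an open subset of an orbifold chart. For example, the exponential map is a local diffeomorphism away from conjugate points. A \emph{deck germ} is a germ $\gamma$ of a diffeomorphism between open subsets of $\mc N$ with $\iota\circ\gamma=\iota$. Deck germs are isometries of $\iota^*g$, and two points have the same image if and only if they are related by a deck germ. Only finitely many deck germs send a given point into a given compact set. Finally, a local lift through $\iota$ of another local diffeomorphism continues uniquely along a path, for as long as it stays in a compact subset of $\mc N$.

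\section{Curvature Pinching}

From now on we assume $\e\leq\frac1{100}$ and $1\leq k\leq\e n$. Then $n\geq1/\e$, and \eqref{eqn_pinching} implies
\begin{equation}\label{eqn_weak}
\Sc>0,\qquad f<\frac{2+5\e}{n}.
\end{equation}
In the next two proofs, $o(1)$ denotes a quantity which tends to zero with $\e$, \emph{uniformly in $n$}. For example, $1/n=o(1)$. We fix $\e$ after these proofs.

Our first lemma shows that the last term in \eqref{eqn_evolQ} has a sign. The idea is to compare $\Rm$ with the nearest curvature tensor of a hypersurface.

\begin{lemma}\label{lem_alg}
If $\e$ is small enough, every algebraic curvature tensor satisfying \eqref{eqn_weak} has
\[
\frac{R_1}{|\Rm|^2}\leq\frac{R_2}{|\Ric|^2},
\]
and equality holds only if it is cylindrical.
\end{lemma}

\begin{proof}
Normalise so that $\Sc=n(n-1)$, and let $X=|\Rm-g\wedge g|^2$. By \eqref{eqn_decomp},
\[
|\Rm|^2=2n(n-1)+X,\qquad|\Ric|^2\leq n(n-1)^2+\tfrac n4X .
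\]
Thus \eqref{eqn_weak} gives $X\leq11\e n^2$, and $|\Rm|^2=(2+o(1))n^2$.

Let $b=g+a$ minimise $|\Rm-b\wedge b|$ subject to $|a|\leq\frac12\sqrt n$, and write
\[
\Rm=B+T,\qquad B=b\wedge b .
\]
Then $|T|\leq\sqrt X=o(n)$. Since $|2g\wedge a|^2=4(n-2)|a|^2+4(\tr a)^2$, we have
\[
2\sqrt X\geq|B-g\wedge g|\geq\big(2\sqrt{n-2}-\sqrt2|a|\big)|a|\geq\sqrt n\,|a| .
\]
So $|a|=o(\sqrt n)$ and the minimum is interior. It follows that $T$ is orthogonal to $b\wedge b'$ for every $b'$, that is,
\begin{equation}\label{eqn_orth}
T(b)=0 .
\end{equation}

Put $p_l=\tr b^l$. We have $\|b\|=o(\sqrt n)$, and each of $p_1$, $p_2$ and
\[
\mu:=p_2-p_4/p_2
\]
equals $(1+o(1))n$. Let $\alpha=p_3/p_2$, so that $|\alpha|\leq\|b\|$. The components of $b^2$ and $b^3$ orthogonal to $b$ are
\[
v=b^2-\alpha b,\qquad z=b^3-(p_4/p_2)b .
\]
The identity $b^3=(b+\alpha g)v+\alpha^2b$ shows that $|z|\leq2\|b\||v|=o(\sqrt n)|v|$. We will compare both quotients in the lemma with $\mu$, measuring errors by
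\[
D=|v|^2+|T|^2 .
\]

We start with $R_1$. By the symmetry of the trilinear form,
\[
R_1=\langle q(B),B\rangle+3\langle q(B),T\rangle+3\langle q(T),B\rangle+\langle q(T),T\rangle .
\]
In a frame which diagonalises $b$, with eigenvalues $\lambda_i$, one computes
\[
q(B)=p_2B+b^2\wedge b^2-2b\wedge b^3,\qquad\langle B,b^r\wedge b^s\rangle=2(p_{r+1}p_{s+1}-p_{r+s+2}).
\]
Therefore
\[
\langle q(B),B\rangle-\mu|B|^2=2\big(p_3^2-p_2p_4+p_6-p_4^2/p_2\big)=-2p_2|v|^2+2|z|^2 .
\]
Using \eqref{eqn_orth}, we estimate the remaining terms by
\begin{align*}
\langle q(B),T\rangle&=\langle v\wedge v,T\rangle\leq\sqrt2|T||v|^2=o(n)|v|^2,\\
\langle q(T),B\rangle&=2|T(b)|^2+\sum_{i,j,p,r}\lambda_i\lambda_j\big(T_{ijpr}^2-2T_{ipjr}T_{jpir}\big)\leq3\|b\|^2|T|^2=o(n)|T|^2,\\
\langle q(T),T\rangle&\leq\tfrac52|T|^3=o(n)|T|^2 .
\end{align*}
Since $|\Rm|^2=|B|^2+|T|^2$, we conclude that $R_1-\mu|\Rm|^2\leq-(1-o(1))nD$. For small $\e$ this gives
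\begin{equation}\label{eqn_R1}
\frac{R_1}{|\Rm|^2}\leq\mu-\frac{D}{3n}.
\end{equation}

Now consider $R_2$. By \eqref{eqn_orth} we have $\Rm(b)=\mu b-z$ and $T(g)=-T(a)$. Hence
\[
\Ric=p_1b-b^2-T(a)=(p_1-\alpha)(b+e),\qquad e:=-\frac{v+T(a)}{p_1-\alpha}.
\]
The tensor $e$ is orthogonal to $b$, and $|e|^2=o(1)D/n$. Since $|\Rm|\leq2n$,
\[
\big|\langle\Rm(b+e),b+e\rangle-\mu|b+e|^2\big|\leq2|z||e|+(|\Rm|+\mu)|e|^2=o(1)D .
\]
Dividing by $|b+e|^2\geq p_2$, we find that $R_2/|\Ric|^2=\mu+o(1)D/n$. Together with \eqref{eqn_R1}, this yields
\[
\frac{R_2}{|\Ric|^2}-\frac{R_1}{|\Rm|^2}\geq\frac{D}{4n}.
\]
If $D=0$, then $\Rm=b\wedge b$ and $b^2=\alpha b$, so $\Rm$ is cylindrical.
\end{proof}

Next we pass from extrinsic to intrinsic pinching by means of the Gauss equation, as Lynch and Nguyen \cite{LN21} did in the case $k=1$.

\begin{lemma}\label{lem_gauss}
If $\e$ is small enough, the induced metric of a submanifold of Euclidean space satisfying \eqref{eqn_extrinsic} is $k$-pinched.
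\end{lemma}

\begin{proof}
We have $\Sc=|H|^2-|h|^2>0$. Fix a point and scale so that $|H|=n$. Let $b$ be the component of $h$ in the direction of $H$, and let $h_\alpha$, $\alpha\geq2$, be the remaining components, which are traceless. Put $p_l=\tr b^l$ and $y=\sum_{\alpha\geq2}|h_\alpha|^2$, and define real numbers
\[
m=\frac{n^2}{p_2+y}>n-k,\qquad m_1=\frac{n^2}{p_2}\geq m .
\]
Then $|b-g|^2+y=n^2/m-n=o(n)$. The tensor $B=b\wedge b$ has Ricci contraction $nb-b^2$, and direct expansion gives
\[
2|nb-b^2|^2-(m_1-1)|B|^2=2m_1\Big|b^2-\frac{p_2}{n}b\Big|^2\geq0 .
\]

By the Gauss equation, $\Rm=B+T$ with $T=\sum_{\alpha\geq2}h_\alpha\wedge h_\alpha$. Here $|T|\leq\sqrt2y$, $|T(g)|\leq y$, and
\[
\langle B,T\rangle=2\sum_{\alpha\geq2}\big(\langle b-g,h_\alpha\rangle^2-\tr(bh_\alpha bh_\alpha)\big)=o(n)y .
\]
Since $|B|^2=(2+o(1))n^2$ and $|nb-b^2|\geq\frac12n^{3/2}$, it follows that
\[
f\leq\frac{2}{m_1-1}\Big(1+o(1)\frac yn\Big)\leq\frac{2}{m_1-1}\Big(1+\frac{y}{p_2}\Big)=\frac{2}{m_1-1}\cdot\frac{m_1}{m}\leq\frac{2}{m-1}. \qedhere
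\]
\end{proof}

\subsection{Preservation of pinching}

By Lemma \ref{lem_alg}, we may apply the maximum principle to \eqref{eqn_evolQ} for as long as \eqref{eqn_weak} holds. Thus, along a Ricci flow of closed orbifolds which is initially $k$-pinched, the maximum of $f$ is nonincreasing and the metric stays $k$-pinched. In particular, $|\Rm|$, $|\Ric|$ and $\Sc$ are comparable.

We also need scale-invariant derivative estimates which survive surgery. Set
\[
u_l=\frac{|\nabla^l\Rm|^2}{\Sc^{l+2}} .
\]
The following argument is adapted from the gradient estimate of Huisken and Sinestrari for mean curvature flow \cite{HS09}.

\begin{lemma}\label{lem_derivs}
Consider a finite sequence of $k$-pinched Ricci flows on closed orbifolds. Suppose that $u_1,u_2\leq A$ on the initial slice of the first flow. Suppose also that each point in the initial slice of a later flow either satisfies $u_1,u_2\leq A$, or has a neighbourhood isometric to an open set in the final slice of the preceding flow. Then $u_1$ and $u_2$ are bounded on all of the flows by a constant depending only on $n$ and $A$.
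\end{lemma}

\begin{proof}
Let $F=|\nabla\Rm|^2$ and $G=\mc Q_{5/(2n)}$. By \eqref{eqn_weak}, $G$ is comparable to $\Sc^2$, so $u=F/(\Sc\,G)$ is comparable to $u_1$. We have $\Box\Sc\geq0$ and
\[
\Box G\geq\tfrac18F-C\,\Sc\,G,\qquad\Box F\leq-2|\nabla^2\Rm|^2+C\,\Sc\,F\leq-\frac{|\nabla F|^2}{2F}+C\,\Sc\,F
\]
wherever $F>0$. Therefore
\[
\Box\log u\leq\Sc\,(C-u/8)+\tfrac12|\nabla\log F|^2-|\nabla\log\Sc|^2-|\nabla\log G|^2 .
\]
At a spatial maximum of $u$ we have $\nabla\log F=\nabla\log\Sc+\nabla\log G$, so the sum of the gradient terms is nonpositive. Hence $\max u$ cannot increase while it exceeds $8C$. Induction over the flows now bounds $u$, and so $u_1$.

With this bound, the standard equations for $|\nabla\Rm|^2$ and $|\nabla^2\Rm|^2$ give, for $l=1,2$,
\[
\Box u_l\leq\Sc\big(-2u_{l+1}+C\sqrt{u_lu_{l+1}}+C(1+u_l)\big)\leq\Sc\big(-u_{l+1}+C'(1+u_l)\big).
\]
Thus $\tilde u=u_2+(C'+1)u_1$ satisfies $\Box\tilde u\leq\Sc\,(C''-\tilde u)$, and the same induction bounds $\tilde u$.
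\end{proof}

\section{Necks and Surgery}

Let $0\leq j<k$ and $m=n-j$, and note that $m\geq99$. A \emph{$\delta$-neck} centred at a point $x$ of an orbifold $(\mc M,g)$ is a local diffeomorphism
\[
\iota:\Sp^m\times B^j_{1/\delta}\to\mc M,\qquad x\in\iota(\Sp^m\times\{0\}),
\]
such that for some $r>0$ the metric $r^{-2}\iota^*g$ is $\delta$-close in $C^{[1/\delta]}$ to the standard product metric. We do not require $\iota$ to be injective, so its image may be arbitrarily collapsed. We call the image a neck as well.

Necks can be recognised from the curvature alone, without any bound on the injectivity radius.

\begin{lemma}\label{lem_detect}
Let $(\mc M_i,g_i,x_i)$ be closed pointed orbifolds. Suppose that $\Rm(x_i)$ converges, in suitable frames, to a cylindrical tensor of rank $m>n-k$. Suppose also that $\nabla^l\Rm\to0$ uniformly on $B(x_i,\rho)$ for every $l\geq1$ and $\rho>0$. Then for each $\delta>0$, the point $x_i$ is the centre of a $\delta$-neck when $i$ is large.
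\end{lemma}

\begin{proof}
Scale so that the limiting tensor is that of the unit cylinder. Let $p^\pm$ be the poles of $\Sp^m$, fix a meridian from $p^+$ to $p^-$, and set
\[
U^\pm=B(p^\pm,3\pi/4)\times B^j_{2/\delta}.
\]
Use the given frame to identify the tangent space of the cylinder at $(p^+,0)$ with that of $\mc M_i$ at $x_i^+=x_i$. The meridian then corresponds to a geodesic of length $\pi$, ending at a point $x_i^-$. Parallel transport identifies the tangent spaces at $(p^-,0)$ and $x_i^-$. Define
\[
\iota_i^\pm=\exp_{x_i^\pm}\circ\exp^{-1}_{(p^\pm,0)}:U^\pm\to\mc M_i .
\]
By the Jacobi equation, the tensors $(\iota_i^\pm)^*g_i$ converge smoothly to the product metric. In particular, $\iota_i^\pm$ are local diffeomorphisms for large $i$.

At the midpoint of the meridian there is a germ $\gamma_i$ which fixes this point, satisfies $\iota_i^-\circ\gamma_i=\iota_i^+$, and has differential tending to the identity. It is an isometry between two metrics which both converge to the product metric. It therefore continues, and remains close to the identity, along all paths of bounded length in a compact subset of $U^+\cap U^-$. This intersection is homotopy equivalent to $\Sp^{m-1}$, so it is simply connected. Consequently $\gamma_i$ extends to $V\times B^j_{3/(2\delta)}$, where $V$ is a fixed band around the equator, and converges smoothly to the identity there.

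Using a cutoff function, choose maps $\tilde\gamma_i\to\mathrm{id}$ which equal $\gamma_i$ near the northern edge of the band and the identity near the southern edge. The required neck is given by $\iota_i^+$ to the north of the band, by $\iota_i^-\circ\tilde\gamma_i$ on the band, and by $\iota_i^-$ to the south.
\end{proof}

\subsection{The standard cap}

Apart from the planes involving the flat factor, the metric
\begin{equation}\label{eqn_cap}
ds^2+w(s)^2g_{\Sp^m}+g_{\R^{j-1}}
\end{equation}
has principal sectional curvatures $\kappa_1=-w''/w$ and $\kappa_2=(1-w'^2)/w^2$. They satisfy
\begin{equation}\label{eqn_capcurv}
\begin{aligned}
\Sc&=2m\kappa_1+m(m-1)\kappa_2,\\
\frac{2}{m-1}|\Ric|^2-|\Rm|^2&=4m\kappa_1(\kappa_2-\kappa_1)+\frac{2m(m+1)}{m-1}\kappa_1^2 .
\end{aligned}
\end{equation}
We fix $s_0>0$ and $w:[0,\infty)\to[0,1]$ such that \eqref{eqn_cap} closes up smoothly at $s=0$, $w=1$ for $s\geq s_0$, $w=1-e^{-1/(s_0-s)}$ just to the left of $s_0$, and
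\[
0<\kappa_1\leq\kappa_2,\qquad\kappa_2\geq1\qquad\text{on }[0,s_0).
\]
To construct $w$, start from the given formula near $s_0$, where $\beta=\kappa_1/\kappa_2$ is a small positive function of $w$. Extend it to a smooth function $\beta:[0,1)\to(0,1]$ equal to $1$ on $[0,\frac12]$, and continue $w$ to the left by solving $\frac{d}{dw}\log(1-w'^2)=2\beta/w$. Then $\kappa_2$ is a nonincreasing function of $w$. It is constant for $w\leq\frac12$, so the profile closes up with a piece of a round sphere. Finally, translate $s$ so that $w(0)=0$.

By \eqref{eqn_capcurv}, the standard cap \eqref{eqn_cap} satisfies
\begin{equation}\label{eqn_capstrict}
f<\frac{2}{m-1},\qquad\Sc>m(m-1)\qquad\text{on }[0,s_0).
\end{equation}

\subsection{Cutting a neck}

For a Euclidean orbifold vector bundle $E$, we write $S(E)$ and $D(E)$ for the unit sphere and disc bundles.

\begin{proposition}\label{prop_surgery}
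There are constants $\delta>0$ and $A<\infty$, depending only on $n$, with the following property. Every $\delta$-neck in a closed orbifold $(\mc M_-,g_-)$ contains a compact domain $S(E)$, which includes the centre of the neck. Here $E$ is a bundle of rank $m+1$ over a compact $j$-dimensional orbifold $\Omega$, whose boundary may be empty. The closed orbifold
\[
\mc M_+=\overline{\mc M_-\setminus S(E)}\ \cup\ D(E|_{\p\Omega})
\]
carries a metric $g_+$ which agrees with $g_-$ outside a compact set $\mc C$, called the cap. The cap replaces a subset of the neck, and each $y\in\mc C$ has the following properties.
\begin{enumerate}
\item[(i)] Some point $y_-$ of the neck satisfies $f(y)\leq f(y_-)$ and $\Sc(y_-)\leq\Sc(y)\leq A\,\Sc(y_-)$.
\item[(ii)] $u_1(y),u_2(y)\leq A$.
\item[(iii)] The ball of radius $A\,\Sc(y)^{-1/2}$ about $y$ contains two points whose scalar curvatures differ by a factor of at least $1+\frac1n$.
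\end{enumerate}
\end{proposition}

If $\p\Omega$ is empty, then $S(E)$ is a component of $\mc M_-$, and the surgery simply discards it. This is always the case when $j=0$.

\begin{proof}
The constant $A$ will be determined by the standard caps. It then suffices to consider an arbitrary sequence of necks with $\delta\to0$, and to carry out the construction along a subsequence. We may assume that $j$ is fixed and $r=1$. We omit the index of the sequence, and write $g$ for both $g_-$ and $\iota^*g_-$. We work over $B^j_{1/(2\delta)}$.

Since $\Sp^m$ is simply connected, each deck germ at a point of $\Sp^m\times\{y\}$ extends to $\Sp^m\times B_1(y)$. Being an isometry of $g$, the extension is smoothly close to an isometry of the standard cylinder. All of our constructions will be invariant under these maps, and will therefore descend to $\mc M_-$.

\emph{Step 1: a sphere bundle.} We first construct a canonical foliation, by a variant of the method of Lagac\'e and Lynch \cite{LL24}. Let $\mc H$ be the sum of the eigenspaces of $\Ric$ with eigenvalue less than $1$. It is a smooth subbundle of rank $j$, close to the $\R^j$ factor, and it inherits a connection.

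Let $\Sigma$ be the graph of $y+\xi$, where $\xi\in C^{2,\alpha}(\Sp^m,\R^j)$ is small and has mean zero. The connection Laplacian on $\mc H|_\Sigma$ has exactly $j$ eigenvalues below $1$. We require the $\mc H$-component of the mean curvature vector of $\Sigma$ to lie in the span of the corresponding eigensections. To write this as an equation, remove from that component its projection onto the span, identify $\mc H$ with $\R^j$, and subtract the mean. For the product metric, the linearisation of the resulting expression at $\xi=0$ is $\xi\mapsto\Delta\xi$, which is invertible on functions of mean zero.

By the implicit function theorem and elliptic regularity, there is a unique solution $\xi_y$ in a fixed neighbourhood of zero. It is smooth, depends smoothly on $y$, and tends to zero with all derivatives as $\delta\to0$. The corresponding spheres $\Sigma_y$ thus form a foliation. By uniqueness, the deck germs preserve it.

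Let $E_y$ be the dual of the space spanned by the eigenfunctions of $\Sigma_y$ with eigenvalues in $(m/2,3m/2)$. We equip it with the $L^2$ inner product. It has dimension $m+1$. Sending a point of $\Sigma_y$ to its normalised evaluation functional gives a diffeomorphism onto the unit sphere of $E_y$, since this is true for the round sphere. So the foliated region is identified with the sphere bundle of a Euclidean vector bundle $E$ over the space of leaves.

A tangent vector $Y$ to the space of leaves has a unique lift $Y^\perp$ orthogonal to the leaf. Define $g_B(Y,Y)$ to be the average of $|Y^\perp|^2$ over the leaf. Among the lifts of $Y$ which move the fibres of $E$ by linear isometries, select the one closest to $Y^\perp$ in $L^2$. This defines a metric connection on $E$. As $\delta\to0$, the metric $g_B$ and the connection converge smoothly to the flat metric and the trivial connection.

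All of these structures are invariant under deck germs. Those which preserve a given leaf form a finite group $\Gamma$, and the others move a small neighbourhood of that leaf off itself. The image of the foliated region is therefore locally of the form $(\Sp^m\times U)/\Gamma$, with $\Gamma$ acting linearly on the fibres. In other words, it is the sphere bundle of an orbifold vector bundle, still denoted by $E$, over a $j$-dimensional orbifold $\mc B$.

\emph{Step 2: the domain $\Omega$.} Let $d(y)$ be the distance in $\mc M_-$ from the centre $x$ to $\iota(\Sigma_y)$. This function is invariant and $2$-Lipschitz. Choose $\Lambda\to\infty$ so slowly that $\Lambda\delta\to0$, and that $\Lambda^{-2}g_B$ converges smoothly on compact sets to the Euclidean metric in the coordinates $y/\Lambda$.

Mollify $d/\Lambda$ at scale $\frac1{10}$, using the exponential map of $\Lambda^{-2}g_B$. This gives an invariant function $\psi$ with $|\psi-d/\Lambda|\leq\frac15$. After passing to a subsequence, $\psi$ converges smoothly on compact sets in the coordinates $y/\Lambda$. By Sard's theorem the limit has a regular value $\lambda\in(1,2)$.

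Let $\Omega\subset\mc B$ be the image of $\{\psi\leq\lambda\}\cap B_{10\Lambda}$. By lifting minimising geodesics from $x$, we see that $\Omega$ is also the image of $\{\psi\leq\lambda\}\cap\overline B_{4\Lambda}$. It is therefore a compact orbifold with smooth boundary, and $x$ lies over its interior. If $\p\Omega$ is empty, we are done.

Otherwise, since $\Lambda\to\infty$, the set $\{\psi\leq\lambda\}$ converges smoothly at unit scale to a half-space around each of its boundary points in $B_{10\Lambda}$. So the $g_B$-distance $s$ from $\Omega$ defines a collar $\p\Omega\times[0,s_0+1]$. Over the collar, identify $E$ with the pullback of $E|_{\p\Omega}$ by parallel transport. Let $\bar g$ be the metric on the sphere bundle determined by the base metric $g_{\p\Omega}+ds^2$, the pullback connection and unit round fibres. Then $g-\bar g\to0$ with all derivatives.

\emph{Step 3: the new metric.} As in Hamilton's surgery \cite{Ha97}, we bend the neck before interpolating. Let $\chi(s)$ be a cutoff function equal to $0$ for $s\leq s_0/4$ and to $1$ for $s\geq s_0/2$. Set $\hat g=\chi g+(1-\chi)\bar g$, and let $\hat g^v$ be the part of $\hat g$ tangent to the leaves in the $\hat g$-orthogonal splitting. Define
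\[
g_+=\hat g+(w(s)^2-1)\hat g^v .
\]
Near $s=0$ this is a connection metric over $\p\Omega$ with fibre $ds^2+w^2g_{\Sp^m}$. It therefore extends smoothly when the spheres over $\p\Omega$ are collapsed to points, and the resulting orbifold is $\mc M_+$. We take $\mc C=\{0\leq s\leq s_0\}$.

In local charts, $g_+$ converges smoothly on $\mc C$ to the standard cap \eqref{eqn_cap}. The scalar curvature of the standard cap is at least $m(m+1)$ at $s=0$, and equals $m(m-1)$ at $s=s_0$. This proves (ii), (iii) and the upper bound for $\Sc$ in (i), with $A$ depending only on the standard caps.

For the rest of (i), put $\eta=w^2-1$. Near $s=s_0$ we have $g_+=g+\eta g^v$, so
\[
\Rm_+=\Rm_--\eta''\,ds^2\wedge g^v+O(|\eta|+|\eta'|),
\]
with a constant which is uniform along the sequence. As $s\nearrow s_0$, the function $\eta''$ is negative and tends to zero, and $(|\eta|+|\eta'|)/|\eta''|\to0$. On the standard cylinder, moving in the direction $ds^2\wedge g^v$ increases $\kappa_1$ and fixes $\kappa_2$. By \eqref{eqn_capcurv}, the derivative of $f$ in this direction is strictly negative and that of $\Sc$ is strictly positive.

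Hence there is $s_1<s_0$, independent of the sequence, such that for small $\delta$ we have $f_+\leq f_-$ and $\Sc_+\geq\Sc_-$ pointwise on $\{s_1\leq s\leq s_0\}$. On $\{0\leq s\leq s_1\}$ the inequalities \eqref{eqn_capstrict} hold with a definite margin. So for small $\delta$ we may take $y_-=x$ there.
\end{proof}

\section{Ricci Flow with Surgery}

Fix $\delta$ and $A$ as in Proposition \ref{prop_surgery}, with $\delta$ so small that $\Sc$ varies by a factor of less than $2$ on any $\delta$-neck. For $K>0$, define
\[
\mc T(K)=2^{-l}\mathbb Z,\qquad\text{where }l\in\mathbb Z\text{ and }2^l\leq K<2^{l+1}.
\]
These sets increase with $K$, and the spacing of $\mc T(K)$ lies in $[1/K,2/K)$. A $\delta$-neck centred at $x$ at time $t$ is called \emph{due} if $t\in\mc T(\Sc(x,t))$.

Starting from a closed $k$-pinched orbifold, we run the Ricci flow until the first later time at which some neck is due. While the curvature is bounded, the candidates for this time form a discrete set. We then choose a maximal family of pairwise disjoint due necks, which is finite by compactness. We apply Proposition \ref{prop_surgery} to each of them, restart the flow, and repeat.

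At a surgery time $t$, we write $t^-$ and $t^+$ for the slices before and after surgery. If no sign is given, we mean $t^-$. A point can be followed backwards in time, through a smooth local Ricci flow, until it lands in a cap. By (i),
\begin{equation}\label{eqn_grid}
\text{if a cap created at time $t$ has a point with $\Sc\leq K$, then $t\in\mc T(2K)$.}
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm_flow}]
By (i), surgery neither increases $\max f$ nor decreases $\min\Sc$. So the metric remains $k$-pinched. Since $\Box\Sc\geq\frac2n\Sc^2$, the process occupies a bounded interval of time. By (ii) and Lemma \ref{lem_derivs}, there is a constant $C$ such that
\begin{equation}\label{eqn_derivs}
|\nabla\Rm|\leq C\,\Sc^{3/2},\qquad|\p_t\Rm|\leq C\,\Sc^2
\end{equation}
throughout.

It suffices to show that $\Sc$ is bounded. Indeed, all surgery times then lie in a single set $\mc T(K)$, so there are finitely many. A nonempty flow after the last of them would develop unbounded curvature in finite time, so the last surgery must leave nothing.

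Suppose then that $\Sc$ is unbounded. Taking the supremum over all slices, define
\[
S=\lim_{K\to\infty}\sup\{f:\Sc\geq K\}<\frac{2}{n-k-1}.
\]

\emph{Step 1: choice of base points.} Choose $(x_i,t_i)$ with $K_i=\Sc(x_i,t_i)\to\infty$ and $f(x_i,t_i)\to S$. By (i) we may take $x_i$ in the slice $t_i^-$. Rescale the flow parabolically by $K_i$. Since $t_i$ is bounded away from zero, the rescaled flows extend arbitrarily far into the past.

We call the times corresponding to $\mc T(8K_i)$ \emph{grid times}. After rescaling, their spacing lies in $[\frac18,\frac14)$. By \eqref{eqn_grid}, a cap containing a point with $\Sc\leq4$ can only be created at a grid time.

Let $t_i'$ be the last grid time strictly before $t_i$. Suppose that $t_i-t_i'\to0$ along a subsequence. By \eqref{eqn_derivs} we can follow $x_i$ back to $(t_i')^+$, and the changes in $f$ and $\Sc$ tend to zero. We then pass to the slice $(t_i')^-$, using (i) if the point lies in a cap. This does not decrease $f$, and it multiplies $\Sc$ by a factor in $[1/A,1]$. We take the resulting point as our new base point, keeping the same rescaling and grid.

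Thus, after passing to a subsequence and translating time, we may assume that
\[
f(x_i,0)\to S,\qquad\Sc(x_i,0)\to\sigma\in(0,1],
\]
and that the last negative grid time $-\tau_i$ is bounded away from zero.

\emph{Step 2: the blow-up is cylindrical.} We claim that $S=\frac{2}{m-1}$ for an integer $m>n-k$, and that the following holds for all $\rho,\tau>0$. For large $i$, the ball $B_{g(0)}(x_i,\rho)$ can be followed back over $[-\tau,0]$ without meeting a cap. On this region, $\nabla^l\Rm\to0$ for every $l\geq1$, and $\Rm$ approaches the cylindrical tensors of rank $m$ with scalar curvature
\begin{equation}\label{eqn_cylinder}
\sigma(t)=\big(\sigma^{-1}-2t/m\big)^{-1}\leq1 .
\end{equation}

By \eqref{eqn_derivs}, there is $\theta>0$, depending only on $n$ and $C$, such that $\Sc$ stays between $\sigma/2$ and $2$ on
\[
B_{g(0)}(x_i,\theta)\times(-\min\{\theta,\tau_i\},0].
\]
In particular this region meets no cap. We take $\theta$ so small that the exponential map of $g(0)$ at $x_i$ is nonsingular on the ball of radius $\theta$, and use it to pull back the flow. By Shi's estimates, a subsequence converges smoothly to a Ricci flow on a ball in $\R^n$.

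The unscaled curvature tends to infinity on these regions. By the definition of $S$, the limit therefore satisfies $\mc Q_S\geq0$, with equality at the centre at time zero. The strong maximum principle, applied to \eqref{eqn_evolQ}, shows that $\mc Q_S$ vanishes identically. Then \eqref{eqn_evolQ} and Lemma \ref{lem_alg} show that $\nabla\Rm=0$ and that $\Rm$ is cylindrical. Its rank $m$ is determined by $S=\frac2{m-1}$. Its scalar curvature solves $\p_t\Sc=\frac2m\Sc^2$, so it is given by \eqref{eqn_cylinder}.

Every subsequential limit has these properties. In particular, $f\to S$ on the whole region, and the limiting scalar curvature is at most $1$. We may therefore repeat the argument about any of its points, with the same $\theta$. Finitely many repetitions, first in space and then in time, cover $B_{g(0)}(x_i,\rho)\times(-\tau_i,0]$ for any given $\rho$. By \eqref{eqn_derivs}, the convergence of $f$ and $\Sc$ is uniform up to the slice $(-\tau_i)^+$.

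Since the limiting Ricci curvature is nonnegative, for large $i$ we have
\begin{equation}\label{eqn_balls}
B_{g(t)}(x_i,\rho/2)\subset B_{g(0)}(x_i,\rho)
\end{equation}
at the times covered so far. Thus, in the slice $(-\tau_i)^+$, the scalar curvature is asymptotically a positive constant on every ball of fixed radius about $x_i$. By (iii), such a ball meets no cap when $i$ is large. We can therefore pass to the slice $(-\tau_i)^-$ and continue in the same way to the preceding grid time. After finitely many steps we cover any given interval $[-\tau,0]$. Shi's estimates then give smooth convergence across the grid times as well, and the claim follows.

\emph{Step 3: a neck which was not cut.} Since $m\geq99$, we have $\sigma(t)\geq\frac34\sigma$ on $[-4/\sigma,0]$. After rescaling, the spacing of $\mc T(\sigma K_i/2)$ is less than $4/\sigma$, so this set contains a time $t_i^*\in[-4/\sigma,0)$. By Step 2 and Lemma \ref{lem_detect}, the point $x_i$ is the centre of a $\delta$-neck at time $t_i^*$ for large $i$. Its unscaled scalar curvature exceeds $\sigma K_i/2$, so this neck is due.

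By maximality, the neck meets one of the necks which were cut at time $t_i^*$. The two necks have comparable scales. Hence the centre of the second lies within a distance of $x_i$ which is bounded independently of $i$. That centre is removed by the surgery. But by Step 2 and \eqref{eqn_balls}, every point within bounded distance of $x_i$ at time $t_i^*$ survives until time zero. This contradiction completes the proof.
\end{proof}

\subsection{The topological classification}

\begin{proof}[Proof of Theorem \ref{thm_main}]
It is clear that (3) implies (1).

Assume (1). We argue by backward induction over the surgeries in Theorem \ref{thm_flow}, starting from the empty set. Suppose that $\mc M_+$ bounds an orbifold $\mc W_+$ built from handles of index less than $k$. Attach $D(E)$ to $\mc W_+$ along $D(E|_{\p\Omega})\subset\mc M_+$. The resulting orbifold has boundary $\mc M_-$.

Morse functions exist on compact orbifolds, including ineffective ones \cite{He09}. So $\Omega$ is obtained from a collar of its boundary by attaching pieces $(D^l\times D^{j-l})/\Gamma$ with $l\leq j$. The part of $D(E)$ over such a piece is $(D^l\times D^{j-l}\times D^{m+1})/\Gamma$, with $\Gamma$ acting orthogonally. This is a handle of index $l<k$, which proves (2).

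Finally, assume (2). It suffices to prove (3) for $\frac{2}{n-k}<c<\frac{4}{n-2}$. The cone $\mc K=\{\Sc>0,\ f<c\}$ is then open and convex, and contains the cylindrical tensors of every rank $m>n-k$. We use the construction of Gromov and Lawson \cite{GL80}, which Hoelzel \cite{Ho16} extended to such cones. We recall it in order to see that it applies to orbifolds.

Suppose that $\mc M_+$ has a metric with curvature in $\mc K$, and that $\mc M_-$ is the boundary which results from attaching a handle of index $j<k$. If $j=0$, we add a round quotient of $\Sp^n$. Otherwise, view the handle as a disc bundle $D(E)$ over $\Omega=D^j/\Gamma$, and put $m=n-j$. Let $\rho$ be the distance in $\mc M_+$ from the zero section $\p\Omega$ of the attaching region.

Take a curve in the $(\rho,z)$-plane with unit tangent $(-\cos\vartheta,\sin\vartheta)$ and curvature $\kappa=\vartheta'$, which begins along $\{z=0\}$. It determines a hypersurface in $\mc M_+\times\R$. For small $\rho$, the Gauss equation shows that the curvature tensor of this hypersurface is
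\[
\Rm_{\mc M_+}+\frac{\sin^2\vartheta}{\rho^2}\big(P\wedge P+O(\rho)\big)+O\Big(\frac{|\kappa|\sin\vartheta}{\rho}\Big),
\]
where $P$ has rank $m$. By convexity, there are $\rho_0,\zeta>0$ such that this tensor lies in $\mc K$ whenever $\rho\leq\rho_0$ and $0\leq\kappa\leq\zeta\sin\vartheta/\rho$.

Since $\mc K$ is open, we can first make $\vartheta$ positive by a slight bend in $\{\rho_0/2\leq\rho\leq\rho_0\}$. We continue in a straight line until $\rho$ is as small as we wish, and then take $\kappa=\zeta\sin\vartheta/\rho$. Along this last arc $\rho^\zeta\sin\vartheta$ is constant, so $\vartheta$ reaches $\pi/2$ at a positive value of $\rho$. Tapering $\kappa$ to zero, we obtain a cylindrical end over $\{\rho=r\}$, with $r$ arbitrarily small.

Identify $E|_{\p\Omega}$ with the normal bundle of $\p\Omega$. Extend the induced metric and the normal connection over $\Omega$, as products near the boundary. Give $S(E)$ the corresponding connection metric with fibres of radius $r$. As $r\to0$, after scaling by $r^{-2}$, this metric converges smoothly in local charts to that of $\Sp^m\times\R^j$. Near the boundary, its difference from the metric on the cylindrical end tends to zero. For small $r$ we may therefore interpolate between the two over a length $r$. This gives a metric on $\mc M_-$ with curvature in $\mc K$, and (3) follows by induction over the handles.
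\end{proof}

\begin{proof}[Proof of Corollary \ref{cor_sub}]
By Lemma \ref{lem_gauss} the induced metric is $k$-pinched, so Theorem \ref{thm_main} applies.
\end{proof}

\end{document}
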